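# The global distribution of poles of the sixth Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every solution of the sixth Painlevé equation is meromorphic on the universal cover of $\mathbb C\setminus\{0,1\}$, the unit disc. For all parameters and all nonconstant solutions we prove that
$$T(r,y)=\frac{4\kappa}{1-r}+O\Big(\log^2\frac1{1-r}\Big),$$
where $\kappa$ is given explicitly by the monodromy. The constant $\kappa$ vanishes exactly when the braid orbit of the monodromy data is bounded. We count the poles, and the $a$-points for every $a$, in every sector of the disc, with a power-saving error. We also obtain elliptic asymptotics at irrational boundary points. For the quantum cohomology of $\mathbb P^2$, the density of poles is determined by the growth of the Markov numbers.

## 1. Introduction

The sixth Painlevé equation is
$$
\begin{aligned}
y_{xx}={}&\frac12\Big(\frac1y+\frac1{y-1}+\frac1{y-x}\Big)y_x^2-\Big(\frac1x+\frac1{x-1}+\frac1{y-x}\Big)y_x\\
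&+\frac{y(y-1)(y-x)}{x^2(x-1)^2}\Big[\alpha+\frac{\beta x}{y^2}+\frac{\gamma(x-1)}{(y-1)^2}+\frac{\delta x(x-1)}{(y-x)^2}\Big].
\end{aligned}\tag{1}
$$
Let $\wp(z;\tau)$ have period lattice $\Lambda=\mathbb Z+\tau\mathbb Z$. Put $(\omega_0,\dots,\omega_3)=(0,\frac12,\frac\tau2,\frac{1+\tau}2)$ and $e_k=\wp(\omega_k)$ for $k=1,2,3$. The function $x(\tau)=(e_3-e_1)/(e_2-e_1)$ is the universal covering $\mathbb H\to\mathbb C\setminus\{0,1\}$. By the Painlevé property, every solution $y$ is meromorphic on $\mathbb H$. The cusps $\mathbb Q\cup\{\infty\}$ lie over the critical points $0,1,\infty$.

### Previous results

Jimbo [J], Dubrovin–Mazzocco [DM] and Guzzetti [G1] described the behaviour of $y$ at a cusp in terms of monodromy. Guzzetti [G1] predicted where the poles lie near a cusp. Their asymptotic positions there were found by Guzzetti [G2] and Shimomura [Sh]. Heu, Joshi and Radnović [HJR] showed that general solutions have unboundedly many poles and zeros. Sasaki [Sa] studied value distribution in sectors of the $x$-plane. He also reports earlier work of Kießling on the uniformized equation, which I have not seen.

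Global results concern special solutions:

- the Picard–Hitchin solutions and their relatives [B, CKL2];
- real solutions on real intervals [EG];
- solutions omitting $0,1,x,\infty$ [EGH].

Guzzetti's survey [G3, §4] states that "we still do not know the global distribution of the poles, except for special choices" of the parameters. For Painlevé I, II and IV, finiteness of the order of growth is a theorem of Shimomura and Steinmetz (see [St]). To my knowledge, even this was unknown for the general solution of (1) on its universal cover.

### New results

Let $p,q$ be coprime. A closed line in direction $p-q\tau$ on $\mathbb C/\Lambda$, avoiding the half-periods, projects under $z\mapsto(\wp(z)-e_1)/(e_2-e_1)$ to a simple closed curve in $\mathbb C\setminus\{0,1,x\}$. Let $\operatorname{tr}(p/q)$ be the trace along this curve of the $SL_2$ monodromy of the Fuchsian system attached to $y$. Only its modulus will matter. In the notation of [J, G1] it is $2\cos\pi\sigma$, where $\sigma$ is the critical exponent at the cusp $p/q$.

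In all four theorems, $\alpha,\beta,\gamma,\delta\in\mathbb C$ are arbitrary and $y$ is any nonconstant solution.

**Theorem 1.** *Let $\xi$ be irrational and not a Liouville number, with continued fraction convergents $p_n/q_n$. Then*
$$L(\xi)=\lim_{n\to\infty}\frac{\log^+|\operatorname{tr}(p_n/q_n)|}{2\pi q_n}$$
*exists, and $L(\xi)^2/(1+\xi^2)$ is bounded. The number*
$$\kappa=\int_{\mathbb R}\frac{L(\xi)^2}{(1+\xi^2)^2}\,d\xi$$
*is positive if and only if the set of all traces $\operatorname{tr}(p/q)$ is unbounded.*

Identify $\mathbb H$ with the disc by $w=(\tau-i)/(\tau+i)$. Let $T$, $N$, $m$ be the usual Nevanlinna functions.

**Theorem 2.** *For every $a\in\mathbb C\cup\{\infty\}$, both $T(r,y)$ and $N(r,a)$ equal*
$$\frac{4\kappa}{1-r}+O\Big(\log^2\frac1{1-r}\Big)\qquad(r\to1).$$

Use the hyperbolic metric $|d\tau|/\operatorname{Im}\tau$. For an interval $J\subset\mathbb R$, possibly unbounded, consider the geodesic rays from $i$ to points of $J$. Let $n_a(R,J)$ count, with multiplicity, the solutions of $y=a$ on these rays within distance $R$ of $i$.

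**Theorem 3.** *For every $a\in\mathbb C\cup\{\infty\}$, uniformly in $J$,*
$$n_a(R,J)=e^{2R}\int_J\frac{L(\xi)^2}{(1+\xi^2)^2}\,d\xi+O\big(Re^{3R/2}\big)\qquad(R\to\infty).$$

In the coordinates $\tau=\xi+it$, this says that the poles have asymptotic density $2L(\xi)^2t^{-3}\,d\xi\,dt$.

Put $h(\tau)=\max_{g\in SL_2(\mathbb Z)}\operatorname{Im}g\tau$.

**Theorem 4.** *Let $\xi$ be as in Theorem 1, with $L(\xi)>0$. Let $\tau_n=\xi+it_n$, where $t_n\to0$ and $h(\tau_n)$ is bounded; for example, $t_n=q_n^{-2}$. There are $u_n\in\mathbb C$ such that the spherical distance between*
$$y(\tau_n+t_n^{3/2}z)\qquad\text{and}\qquad\frac{\wp\big(u_n+L(\xi)\,t_n^{1/2}z;\tau_n\big)-e_1(\tau_n)}{e_2(\tau_n)-e_1(\tau_n)}$$
*tends to zero, locally uniformly in $z\in\mathbb C$.*

### Consequences

**The exceptional solutions.** The traces are bounded exactly when the braid orbit of the monodromy data on the Fricke cubic surface is bounded. By Cantat–Loray [CL, Theorem C], an infinite bounded orbit is real and lies in the bounded component of the smooth part of the real cubic. Finite orbits correspond to algebraic and Riccati-type solutions (see [CL, §1]).

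Every other solution therefore has order exactly one in the disc, and has no deficient value. For the exceptional solutions we get the upper bound $T=O(\log^2\frac1{1-r})$, but no asymptotic formula.

**Quantum cohomology of $\mathbb P^2$.** This is the case that motivated [G1]. The parameters are $(\frac92,0,0,\frac12)$, the monodromy triple is $(3,3,3)$, and an entry $x_j$ of a triple gives the trace $2-x_j^2$. Up to signs and permutations, braids act by $x_j\mapsto x_kx_l-x_j$ [G1, §6].

The same recursion, with the same initial values, gives the traces $2\cosh(\ell/2)$ of the simple closed geodesics on the modular punctured torus. These traces are three times the Markov numbers. Identify the homology of that torus with $\mathbb Z^2$ so that the two initial triples of slopes agree. Then $|\operatorname{tr}(p/q)|=2\cosh\ell(p,q)$.

McShane and Rivin [MR] proved that the length $\ell$ extends to a norm on $\mathbb R^2$, whose unit ball has a corner at every rational slope. Hence
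$$L(\xi)=\frac{\ell(\xi,1)}{2\pi}.$$
The angular density of the poles is thus positive and continuous, with a corner at every rational number.

### Method

As in the elliptic representation of [G1], we compare $y$ with free motion on an elliptic curve. The new point is an estimate valid on all of $\mathbb H$. Along every geodesic, a suitable energy $Z$ follows the equation $\dot Z=|Z|$ with error $O(h)$, however large $Z$ is. Correcting an energy near the poles is an idea familiar from work of Boutroux, Shimomura and Steinmetz on the other Painlevé equations.

## 2. The elliptic form and the energy

Write $t=\operatorname{Im}\tau$. A prime denotes $d/d\tau$. In Lemmas 1–5, constants depend only on the parameters of (1).

Let $\Sigma\subset\mathbb H$ be the discrete set where $y\in\{0,1,x,\infty\}$. Off $\Sigma$, write $y=(\wp(u;\tau)-e_1)/(e_2-e_1)$. Then (1) takes the elliptic form of Fuchs, Painlevé and Manin [Ma]:
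$$u''=-U_u,\qquad U(u,\tau)=\frac1{4\pi^2}\sum_{k=0}^3\alpha_k\,\wp(u+\omega_k;\tau),\tag{2}$$
where $(\alpha_0,\dots,\alpha_3)=(\alpha,-\beta,\gamma,\frac12-\delta)$. Define
$$b=\frac{\operatorname{Im}u}{t},\qquad v=u'-b,\qquad P=v^2+2U.$$

The following *symmetries* preserve the form of (2) and permute the $\alpha_k$:

- $u\mapsto\pm u+\frac12(m+n\tau)$, with $m,n\in\mathbb Z$;
- $(u,\tau)\mapsto(u/j,\,g\tau)$, where $g\in SL_2(\mathbb Z)$ has bottom row $(c,d)$ and $j=c\tau+d$.

If $u=b_0+b\tau$ with $b_0$ real, then $v\,d\tau=db_0+\tau\,db$. So the first symmetry sends $v$ to $\pm v$ and fixes $U$. The second sends $(v,U)$ to $(jv,j^2U)$. Hence $P$ is single-valued on $\mathbb H\setminus\Sigma$, and **the form $P\,d\tau$ is invariant under all symmetries.**

**Lemma 1.** *Let $t\ge1/5$.*

*(a) If $\operatorname{dist}(u,\frac12\Lambda)\ge1/50$, then $U=O(1)$ and $U_\tau+bU_u=O(1/t)$.*

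*(b) If $|u|\le1/25$ and $X=u^2$, then $U=\alpha_0/(4\pi^2X)+V(X,\tau)$. Here $V$ is holomorphic, $V$ and $V_X$ are $O(1)$, and $V_\tau=O(1/t)$.*

*Proof.* With $f(z)=\pi^2/\sin^2\pi z$,
$$\wp(u;\tau)=\sum_nf(u+n\tau)-\frac{\pi^2}3-\sum_{n\ne0}f(n\tau).$$
At a fixed distance from $\mathbb Z$, the function $f$ and its derivatives are $O(e^{-2\pi|\operatorname{Im}z|})$. Each $u$-dependent term of $U$ is a multiple of $f(z)$ with $z=u+\frac12(m+n\tau)$. The operator $\partial_\tau+b\partial_u$ turns this term into $t^{-1}(\operatorname{Im}z)f_z(z)$. Summing gives (a).

For (b), note that $U$ is even and that distinct points of $\frac12\Lambda$ are at least $1/10$ apart. The $\tau$-dependent terms and their derivatives have sums that are exponentially small in $t$. ∎

Near a half-period, move that half-period to $0$ by a symmetry and put
$$X=u^2,\qquad Y=uu',\qquad K=u'^2+2U.$$
Then (2) gives
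$$X'=2Y,\qquad Y'=K-2V-2XV_X,\qquad K'=2V_\tau,\qquad Y^2=XK+O(1).\tag{3}$$
The function $X$ is holomorphic at points of $\Sigma$, because $y$ is meromorphic. By (3), so are $Y$ and $K$. Expanding $P=K-2u'b+b^2$ gives
$$P=K+\frac{iY}t\Big(1-\frac{\bar X}{|X|}\Big)+\frac{|X|-\operatorname{Re}X}{2t^2}.\tag{4}$$
Consequently, for $|u|\le1/25$ and $t\ge1/5$,
$$|Y|^2\le C(1+|K|),\qquad P=K+O(1+|Y|),\qquad1+|P|\asymp1+|K|.\tag{5}$$
In particular $P$ is locally bounded. At each point of $\Sigma$ we define $P$ to be one of its limit values there.

We will use that $h\ge\sqrt3/2$, that $h(i)=1$, and that $\log h$ is $1$-Lipschitz in the hyperbolic metric.

## 3. Transport of the energy

Let $\tau(s)$ be a unit-speed geodesic, and let a dot denote $d/ds$. Then $|\dot\tau|=t$ and $\ddot\tau=-i\dot\tau^2/t$. Put
$$Z(s)=iP(\tau(s))\,\dot\tau(s).$$
This is invariant under the symmetries, and $|Z|=t|P|$. Let $\Phi_s$ be the flow of the Lipschitz equation $\dot Z=|Z|$ on $\mathbb C$.

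**Lemma 2.** *For $s_0\le s_1\le s_0+1$,*
$$\big|Z(s_1)-\Phi_{s_1-s_0}(Z(s_0))\big|\le C\,h(\tau(s_0)).$$

*Proof.* By approximation we may assume that the segment avoids $\Sigma$. After a modular transformation, $t=h$ at $s_0$. Then $t>1/5$ and $t\asymp h(\tau(s_0))$ on the whole segment. Define
$$\mathcal N(P)=\frac it\big(P\dot\tau-|P|\,\overline{\dot\tau}\big).$$
This is $2$-Lipschitz in $P$, and $\mathcal N(v^2)=-2v\operatorname{Im}(v\dot\tau)/t$ for every $v\in\mathbb C$.

*Step 1: away from the half-periods.* We have $\dot b=\operatorname{Im}(v\dot\tau)/t$. By (2),
$$\dot P=\mathcal N(v^2)+2(U_\tau+bU_u)\dot\tau.$$
Where $\operatorname{dist}(u,\frac12\Lambda)\ge1/50$, Lemma 1(a) therefore gives
$$\dot P=\mathcal N(P)+O(1).\tag{6}$$

*Step 2: near a half-period, at high energy.* Let $|u|\le1/25$. By (5), we can fix $M$ so that $|P|\ge M$ implies $|K|\ge1$. Suppose $|P|\ge M$, and put
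$$k=\sqrt K,\qquad\hat u=Y/k,\qquad\hat v=k-\frac{\operatorname{Im}\hat u}t,\qquad\hat P=\hat v^2.$$
The function $\hat P$ does not depend on the sign of $k$. From (3),
$$\hat u=O(1),\qquad k'=O\Big(\frac1{t|k|}\Big),\qquad\hat u'=k+O\Big(\frac1{|k|}\Big).$$
Hence $d\hat v/ds=-\operatorname{Im}(\hat v\dot\tau)/t+O(1/|k|)$. Since $\hat v=O(|k|)$, the function $\hat P$ also satisfies (6).

Next, $\hat P$ is given by (4) with $X$ replaced by $\hat X=Y^2/K$, the middle term being $0$ if $Y=0$. We have $\hat X-X=O(1/|K|)$, and so
$$\Big|\frac X{|X|}-\frac{\hat X}{|\hat X|}\Big|\le\min\Big(2,\ \frac{2|X-\hat X|}{|\hat X|}\Big)\le\min\Big(2,\ \frac C{|Y|^2}\Big).$$
It follows that
$$\hat P-P=O\Big(\frac1{t(1+|Y|)}\Big).\tag{7}$$

*Step 3: gluing.* Let $\chi(X)$ be a smooth cutoff, equal to $1$ for $|u|\le1/50$ and to $0$ for $|u|\ge1/30$. Where $|P|\ge M$, put $\tilde P=P+\chi\cdot(\hat P-P)$ near each half-period, and $\tilde P=P$ elsewhere.

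By (3), $\dot\chi=O(t|Y|)$. So (7) gives $\dot\chi\,(\hat P-P)=O(1)$, and $\tilde P$ satisfies (6). For $\tilde Z=i\tilde P\dot\tau$, the geodesic equation now gives
$$\frac{d\tilde Z}{ds}=|\tilde Z|+O(t),\qquad\tilde Z-Z=O(1).$$
Gronwall's inequality proves the lemma on every subsegment on which $|P|\ge M$.

*Step 4: low energy.* Suppose $|P|\le M$ somewhere on the segment. Apply Step 3 before the first such time and after the last one. This shows that $Z(s_0)$ and $Z(s_1)$ are both $O(h(\tau(s_0)))$, which implies the claim. ∎

## 4. Geodesic rays

Put $Z^\pm=\frac12(|Z|\pm\operatorname{Re}Z)$. These are $1$-Lipschitz functions of $Z$, and
$$Z=\big(\sqrt{Z^+}\pm i\sqrt{Z^-}\big)^2,\qquad(\Phi_sZ)^\pm=e^{\pm s}Z^\pm.$$
For $g\in SL_2(\mathbb R)$ consider the ray $\tau(s)=g(ie^{-s})$, $s\ge0$, which ends at $g(0)$. Write $h(s)=h(\tau(s))$ and
$$E(s)=\int_0^\infty e^{-|s-\sigma|}h(\sigma)\,d\sigma.$$
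Call the ray *tame* if $E(0)<\infty$. In that case $e^{-s}E(s)\to0$, by dominated convergence.

Tameness depends only on the endpoint $\xi$, since asymptotic rays stay a bounded distance apart. It holds for non-Liouville irrationals. Indeed,
$$h(\tau)=\max_{(p,q)\in\mathbb Z^2\setminus0}\frac t{|p-q\tau|^2},$$
so a bound $|q\xi-p|\ge c|q|^{-N}$ gives $t\,h(\xi+it)=O(t^{2/(N+1)})$.

**Lemma 3.** *On a tame ray, $\lambda(g)=\lim_{s\to\infty}e^{-s}Z(s)$ exists and is nonnegative. Moreover,*
$$|Z^+(s)-\lambda(g)e^s|\le CE(s),\qquad Z^-(s)\le e^{-s}|Z(0)|+CE(s).$$

*Proof.* Lemma 2 gives $|Z^\pm(s_1)-e^{\pm(s_1-s_0)}Z^\pm(s_0)|\le Ch(s_0)$. Sum the increments of $e^{-\sigma}Z^+(\sigma)$ over unit steps in $[s,\infty)$. Sum those of $e^\sigma Z^-(\sigma)$ over steps in $[0,s]$. Since $\log h$ is Lipschitz, the sums are bounded by constant multiples of the corresponding integrals. ∎

If $(\tilde p,\tilde q)^T=g^{-1}(p,q)^T$, direct calculation gives
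$$\frac{(p-q\tau(s))^2}{i\dot\tau(s)}=\big(\tilde p\,e^{s/2}-i\tilde q\,e^{-s/2}\big)^2.\tag{8}$$
The rays from $i$ correspond to
$$k_\theta=\begin{pmatrix}\sin\theta&\cos\theta\\-\cos\theta&\sin\theta\end{pmatrix},\qquad\theta\in\mathbb R/\pi\mathbb Z,$$
and end at $\cot\theta$. Write $\langle\cdot\rangle=\frac1\pi\int_0^\pi\cdot\,d\theta$. At fixed $s$, this is the mean over the circle $|w|=\tanh(s/2)$.

**Lemma 4.** *On the rays from $i$, both $\langle h(s)\rangle$ and $\langle E(s)\rangle$ are $O(1+s)$.*

*Proof.* By (8),
$$h(s)\le1+\sum_{0<p^2+q^2\le e^s}\big(\tilde p^2e^s+\tilde q^2e^{-s}\big)^{-1}.$$
Each summand has mean $1/(p^2+q^2)$. This gives the bound for $h$, and the bound for $E$ follows by integration. ∎

## 5. Energy and monodromy

Let $\zeta$ be the Weierstrass zeta function, and put $\eta_1=\zeta(z+1)-\zeta(z)$. Pull the Fuchsian equation attached to $y$ back to $\mathbb C/\Lambda$ and put it in normal form. By Chen–Kuo–Lin [CKL1, §§1.3, 4], the result is $f_{zz}=I(z)f$, where
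$$
\begin{aligned}
I&=\sum_k(2\alpha_k-\tfrac14)\wp(z+\omega_k)+\tfrac34\big(\wp(z+u)+\wp(z-u)\big)+A\big(\zeta(z+u)-\zeta(z-u)\big)+B,\\
A&=2\pi iu'+\tfrac12\zeta(2u)-\eta_1u,\\
B&=A^2-A\zeta(2u)-\tfrac34\wp(2u)-\sum_k(2\alpha_k-\tfrac14)\wp(u+\omega_k).
\end{aligned}
$$
The singularities $\pm u$ are apparent. The trace of the monodromy along a line in direction $p-q\tau$ is $\pm\operatorname{tr}(p/q)$, independently of $\tau$. In [CKL1] the parameters are nonresonant. The facts just stated are analytic identities in the parameters and initial data, so they hold in general.

This equation respects the symmetries. To see this, note that $\hat\zeta(z)=\zeta(z)-\eta_1z+2\pi i\operatorname{Im}z/t$ is doubly periodic and has modular weight one. We have $A=2\pi iv+\frac12\hat\zeta(2u)$. The remaining zeta functions in $I$ occur in the elliptic combination $\zeta(z+u)-\zeta(z-u)-\zeta(2u)$. So $I$ has weight two. It is unchanged when $z$ and $u$ are shifted by the same half-period and the $\alpha_k$ are permuted accordingly.

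**Lemma 5.** *If $p,q$ are coprime and $\frac12<|p-q\tau|^2/t<5$, then*
$$\log^+|\operatorname{tr}(p/q)|=2\pi\big|\operatorname{Im}\big((p-q\tau)\sqrt{P(\tau)}\big)\big|+O(1).$$

*Proof.* We may assume $\tau\notin\Sigma$. By a modular transformation, we may also assume that $(p,q)=(1,0)$, $\frac15<t<2$ and $|\operatorname{Re}\tau|\le\frac12$.

The poles of $I$ lie at no more than four heights modulo $t$. So some horizontal line stays at distance at least $1/40$ from all of them. We claim that on this line
$$I(z)=-4\pi^2P+O\big(1+\sqrt{|P|}\big).\tag{9}$$
If $\operatorname{dist}(u,\frac12\Lambda)\ge1/25$, this follows from $A=2\pi iv+O(1)$ and $P=v^2+O(1)$.

Otherwise we may assume $|u|\le1/25$. Then $A(\zeta(z+u)-\zeta(z-u))=O(|Au|)=O(1+|Y|)$. Since $\sum_k\wp(u+\omega_k)=4\wp(2u)$,
$$B=(2\pi iu'-\eta_1u)^2+\tfrac14\big(\wp(2u)-\zeta(2u)^2\big)-8\pi^2U=-4\pi^2K+O(1+|Y|).$$
Now (5) gives (9).

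Write $I=k^2+I_1$, where $k^2=-4\pi^2P$ and $\operatorname{Re}k\ge0$. We must show that $\log^+|\operatorname{tr}|=\operatorname{Re}k+O(1)$. This is clear if $|k|\le1$. Otherwise $|I_1/k|\le C_1$, and the functions $f_\pm=f\pm f_z/k$ satisfy
$$\partial_zf_\pm=\pm kf_\pm\pm\frac{I_1}{2k}(f_++f_-).$$
Gronwall's inequality gives $|\operatorname{tr}|\le2e^{\operatorname{Re}k+C_1}$.

For the lower bound we may assume $\operatorname{Re}k>C_1$. Then the cone $|f_-|\le|f_+|$ is forward invariant, and inside it $\log|f_+|$ increases at rate at least $\operatorname{Re}k-C_1$. The coefficients are periodic, so the monodromy has spectral radius at least $e^{\operatorname{Re}k-C_1}$. Its determinant is $1$, so $|\operatorname{tr}|\ge e^{\operatorname{Re}k-C_1}-1$. ∎

**Proof of Theorem 1.** Let $g\in SL_2(\mathbb R)$ have $g(0)=\xi$ and lower right entry $d$. For the convergents,
$$\tilde p_n=d(p_n-q_n\xi),\qquad\tilde q_n\sim q_n/d,\qquad|\tilde p_n\tilde q_n|\le1+o(1).$$
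Choose $s$ with $e^s=\tilde q_n^2$. By (8), $|p_n-q_n\tau|^2/t=1+\tilde p_n^2\tilde q_n^2$, so Lemma 5 applies. Also by (8),
$$(p_n-q_n\tau)^2P=(\tilde p_n\tilde q_n-i)^2Z(s).$$
Therefore
$$\log^+|\operatorname{tr}(p_n/q_n)|=2\pi\sqrt{Z^+(s)}+O\big(1+\sqrt{Z^-(s)}\big).$$
Divide by $2\pi e^{s/2}$ and use Lemma 3. This shows that $L(\xi)$ exists and that
$$\lambda(g)=d^2L(\xi)^2.\tag{10}$$

Fix one $\tau\notin\Sigma$. The loop in direction $p-q\tau$ can be deformed to a path of length $O(|p|+|q|)$ that keeps a fixed distance from the poles of $I$. Hence $\log^+|\operatorname{tr}(p/q)|\le C_y(|p|+|q|)$. So $L^2/(1+\xi^2)$ is bounded.

If the traces are bounded, then $\kappa=0$. Conversely, suppose $\kappa=0$. Given coprime $p,q$, choose $g_0\in SL_2(\mathbb Z)$ with first column $(p,q)^T$, and put $\tau_0=g_0(i)$. By (10), $\lambda(g_0k_\theta)=0$ for almost every $\theta$. Since $h$ is modular invariant, Lemmas 3 and 4 apply to these rays and give
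$$\tfrac12|P(\tau_0)|\operatorname{Im}\tau_0=\langle Z^+(0)\rangle\le C\langle E(0)\rangle\le C'.$$
As $|p-q\tau_0|^2=\operatorname{Im}\tau_0$, Lemma 5 bounds $\operatorname{tr}(p/q)$ independently of $p/q$. ∎

From now on constants may depend on $y$ and $a$, and we write $r=\tanh(R/2)$. Put $\lambda(\theta)=\lambda(k_\theta)=L(\cot\theta)^2\sin^2\theta$. This function is bounded, and under $\xi=\cot\theta$,
$$\lambda(\theta)\,|d\theta|=\frac{L(\xi)^2}{(1+\xi^2)^2}\,|d\xi|.\tag{11}$$

## 6. The characteristic function

Following the classical idea of the tau function, we construct a holomorphic denominator for $y$.

Let $\vartheta(u,\tau)$ be the odd Jacobi theta function, so that $\vartheta(u+1)=-\vartheta(u)$ and $\vartheta(u+\tau)=-e^{-\pi i\tau-2\pi iu}\vartheta(u)$. Let $\eta$ be Dedekind's function. Along the solution put
$$\Omega=2\,d\log\frac{\vartheta(u(\tau),\tau)}{\eta(\tau)}+2\pi i\,(u'^2+2U)\,d\tau.$$
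This form is unchanged by $u\mapsto-u$, $u\mapsto u+1$ and $u\mapsto u+\tau$. So it is holomorphic and single-valued on $\mathbb H\setminus\Sigma$.

At a pole of $y$, take $u$ near $0$. Then $\Omega-d\log X$ is holomorphic, so the residue of $\Omega$ is the order of the pole. At any other point $\tau_0\in\Sigma$ we have $\vartheta\ne0$, and (3) gives $\Omega/d\tau=O(1+|u'|)=O(|\tau-\tau_0|^{-1/2})$. That singularity is removable.

Thus $G=\exp\int\Omega$ is holomorphic on $\mathbb H$, and its zeros are exactly the poles of $y$, with multiplicity. Put
$$\Psi=\log|G|+\log^+|y|.$$

**Lemma 6.** *For $s\ge1$, we have $\big\langle|\Psi-2\pi\lambda(\theta)e^s|\big\rangle=O(s^2)$.*

*Proof.* The classical function $\Gamma(u,\tau)=\log|\vartheta/\eta|-\pi tb^2$ is even, doubly periodic and modular invariant. The difference $S=\log|G|-2\Gamma$ extends continuously to $\mathbb H$. We have
$$d(tb^2)=b^2dt+2b\operatorname{Im}(v\,d\tau),\qquad u'^2+2U=P+2bv+b^2.$$
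These identities give $dS=-2\pi\operatorname{Im}(P\,d\tau)$. Along a ray, therefore,
$$\dot S=2\pi\operatorname{Re}Z=2\pi(Z^+-Z^-).$$
Integrating and using Lemmas 3 and 4, we get $\langle|S-2\pi\lambda e^s|\rangle=O(s^2)$.

By Lemma 4 it remains to prove $\Psi-S=2\Gamma+\log^+|y|=O(h)$. Pass to modular coordinates with $t=h$ and $|\operatorname{Im}u|\le t/2$. The product formula for $\vartheta$ gives $\Gamma=\log|\sin\pi u|+O(t)$. The series for $\wp$ gives $\wp(u)=\pi^2/\sin^2\pi u+O(1)$.

In these coordinates $y=(\wp(u)-e_k)/(e_l-e_k)$ for some $k\ne l$. Here $e_k=O(1)$ and $\log|e_l-e_k|=O(t)$. Hence
$$2\Gamma+\log^+|y|=\log(1+|\sin\pi u|^2)+O(t)=O(t).\qquad∎$$

By Jensen's formula, $T(r,y)=\langle\Psi\rangle_{s=R}+O(1)$. By (11), $\langle\lambda\rangle=\kappa/\pi$. Since $e^R=\frac2{1-r}-1$, Lemma 6 gives
$$T(r,y)=2\kappa e^R+O(R^2)=\frac{4\kappa}{1-r}+O\Big(\log^2\frac1{1-r}\Big).\tag{12}$$

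## 7. The proximity functions

**Lemma 7.** *For every $a\in\mathbb C\cup\{\infty\}$, we have $m(r,a)=O(R^2)$.*

With (12) and the first main theorem, this proves **Theorem 2**.

*Proof.* Put $\rho(x)=1/|x|+1/|x-1|$. The expansions of the modular function $x(\tau)$ at the cusps give
$$\big|\log|x|\big|+\big|\log|x-1|\big|\le Ch,\qquad\rho(x)|\dot x|\asymp h.\tag{13}$$
In particular $T(r,x)=O(R)$, by Lemma 4.

Let $F\not\equiv0$ be meromorphic in the disc, with $T(r,F)=O((1-r)^{-N})$ for some $N$. The lemma on the logarithmic derivative [H, Ch. 2] gives $m(r,F_w/F)=O(R)$. By (13),
$$m(r,F_x/F)=O(R).\tag{14}$$
By (12), this applies to $F=y-a$ for finite $a$, and then to $y_x$.

We also need a form of Gronwall's inequality. Let $D$ be positive and locally Lipschitz on $\mathbb H\setminus\Sigma$. Suppose that $|\dot D|\le ChD$ along rays wherever $D\le e^{-Ch}$. Then
$$\langle\log^+(1/D)\rangle_{s=R}=O(R^2).\tag{15}$$
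To see this, fix a circle $s=s_*$ that avoids $\Sigma$. Almost every ray avoids $\Sigma$ beyond that circle. On such a ray, integrate from the last time at which $D\ge e^{-Ch}$, or from $s_*$ if there is none. Since $h(s)\le1+\int_0^sh$, we obtain $\log^+(1/D)\le C'(1+\int_0^Rh)$. Lemma 4 now gives (15).

For finite $a$, put $F=y-a$ and
$$Q_a(x)=(a-x)^2\big[\alpha a^2(a-1)^2+\beta x(a-1)^2+\gamma(x-1)a^2\big]+\delta x(x-1)a^2(a-1)^2.$$

*Case 1: $Q_a\not\equiv0$.* We use Mohon'ko's argument. Clearing denominators in (1) expresses $Q_a(x)$ as a polynomial in $x,F,F_x,F_{xx}$ in which every term contains $F$, $F_x$ or $F_{xx}$. So where $|F|\le1$, the quantity $|Q_a(x)/F|$ is bounded by a polynomial in $|x|$, $|F_x/F|$ and $|F_{xx}/F|$. Also $m(r,1/Q_a(x))=O(R)$, by the first main theorem. Thus (14) gives $m(r,a)=O(R)$.

*Case 2: $a=0$ and $Q_0\equiv0$.* Then $\beta=0$. Locally write $y=f^2$. Equation (1) becomes
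$$
\begin{aligned}
f_{xx}={}&ff_x^2\Big(\frac1{y-1}+\frac1{y-x}\Big)-\Big(\frac1x+\frac1{x-1}+\frac1{y-x}\Big)f_x\\
&+\frac{f(y-1)(y-x)}{2x^2(x-1)^2}\Big[\alpha+\frac{\gamma(x-1)}{(y-1)^2}+\frac{\delta x(x-1)}{(y-x)^2}\Big].
\end{aligned}
$$
Put $D=|f|+|f_x|/\rho$. Suppose $D^2\le\frac12\min(1,|x|)$. Then $|y-1|\asymp1$ and $|y-x|\asymp|x|$, so $|f_{xx}|\le C\rho^2D$. Since $|\nabla\rho|\le\rho^2$, we get $|\dot D|\le C\rho|\dot x|D$. By (13), the estimate (15) applies. Finally,
$$\frac1{|y|}=\frac1{D^2}\Big(1+\frac{|y_x/y|}{2\rho}\Big)^2,$$
so $m(r,0)=O(R^2)$.

*Case 3: $a=1$ or $a=\infty$.* Cases 1 and 2 settle the value $0$ for all parameters. The half-period shifts give the solutions
$$\frac xy,\qquad\frac{x(y-1)}{y-x},\qquad\frac{y-x}{y-1}$$
of equations of the form (1). Apply the result for the value $0$ to these functions; it is trivial if one of them is constant. By (13), we find that $m(r,\infty)$, $m(r,1)$ and $m(r,1/(y-x))$ are all $O(R^2)$.

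*Case 4: $a\ne0,1,\infty$ and $Q_a\equiv0$.* Setting $x=a$ shows that $\delta=0$. With $W=x(x-1)y_x/(y-x)$, equation (1) becomes
$$
\begin{aligned}
x(x-1)y_x&=(y-x)W,\\
x(x-1)W_x&=\frac12\Big[\frac{(2y-1)(y-x)}{y(y-1)}-1\Big]W^2+y(y-1)\Big[\alpha+\frac{\beta x}{y^2}+\frac{\gamma(x-1)}{(y-1)^2}\Big].
\end{aligned}
$$
The right sides are affine in $x$ and holomorphic near $(y,W)=(a,0)$. They vanish at that point for all $x$. So $D=|F|+|W|$ satisfies $|\dot D|\le C\rho|\dot x|D$ when $D$ is small. It never vanishes, by uniqueness of solutions. Hence (15) applies. The identity
$$\frac1{|F|}=\frac1D\Big(1+\frac{|x(x-1)|}{|y-x|}\Big|\frac{F_x}F\Big|\Big),$$
together with (14) and Case 3, completes the proof. ∎

## 8. Proof of Theorem 3

Put $\Psi_a=\log|(y-a)G|$ for finite $a$, and $\Psi_\infty=\log|G|$. Then $\frac1{2\pi}\Delta\Psi_a$ is the counting measure of the $a$-points. By Lemmas 6 and 7,
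$$\big\langle|\Psi_a-2\pi\lambda(\theta)e^s|\big\rangle=O(s^2).\tag{16}$$

Let $0<\varepsilon<1$. Take smooth cutoffs $\varphi(\theta)$ and $\psi(s)$ as follows.

- The function $\varphi$ approximates the indicator of the arc $\{\cot\theta\in J\}$, with transitions of width $\varepsilon$.
- The function $\psi$ rises from $0$ to $1$ on $[1,2]$, and falls back to $0$ on an interval of length $\varepsilon$ adjacent to $R$.

Their derivatives of order $j\le2$ are $O(\varepsilon^{-j})$ on the transitions of width $\varepsilon$.

The metric is $ds^2+4\sinh^2s\,d\theta^2$. So the sum of $\varphi\psi$ over the $a$-points equals
$$\frac1\pi\iint\Psi_a\Big[\varphi\,\partial_s(\psi_s\sinh s)+\frac{\varphi_{\theta\theta}\,\psi}{4\sinh s}\Big]\,ds\,d\theta.$$
By (16) and the boundedness of $\lambda$, the second term contributes $O(R/\varepsilon+\varepsilon^{-2})$.

In the first term, replacing $\Psi_a$ by $2\pi\lambda e^s$ costs $O(R^2e^R/\varepsilon)$. After two integrations by parts, what remains is
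$$2\int\lambda\varphi\,d\theta\int\psi e^{2s}\,ds=e^{2R}\int_{\cot\theta\in J}\lambda\,d\theta+O(\varepsilon e^{2R}+1).$$

Choose the cutoffs first from inside and then from outside. Up to the finitely many points with $s\le2$, the two sums bound $n_a(R,J)$ from below and above. Now take $\varepsilon=Re^{-R/2}$ and use (11). ∎

## 9. Proof of Theorem 4

On the vertical ray to $\xi$ we have $t=e^{-s}$ and $Z=tP$. So Lemma 3 and (10) give $t_n^2P(\tau_n)\to L(\xi)^2$.

Move $\tau_n$ into a fixed compact set by a modular transformation with automorphy factor $j_n$ at $\tau_n$. Denote the transformed quantities by a star. Then $|j_n|^2\asymp t_n$, and the point $\tau_n+t_n^{3/2}z$ is sent to
$$\tau_n^*+\varepsilon_nz\,(1+o(1)),\qquad\varepsilon_n=t_n^{3/2}/j_n^2\to0.$$
Pass to a subsequence along which the permutation of the half-periods is fixed, the points $\tau_n^*$ and $u^*(\tau_n^*)$ converge (the latter modulo the lattice), and $L(\xi)t_n^{1/2}/j_n\to\nu\ne0$. Then $\varepsilon_n^2P^*(\tau_n^*)\to\nu^2$.

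Rescale by $\tau^*=\tau_n^*+\varepsilon_nz$ and drop the stars. Away from the half-periods, the equation is $u_{zz}=-\varepsilon_n^2U_u$. Near a half-period, put $Y_1=\varepsilon_nY$ and $K_1=\varepsilon_n^2K$. Then (3) becomes
$$X_z=2Y_1,\qquad(Y_1)_z=K_1+O(\varepsilon_n^2),\qquad(K_1)_z=O(\varepsilon_n^3),\qquad Y_1^2=XK_1+O(\varepsilon_n^2).$$
Both systems, and the change of variables between them, are holomorphic at $\varepsilon_n=0$. By (5), the initial data converge along a further subsequence, with $u_z^2\to\nu^2$ or $K_1\to\nu^2$ respectively.

In both descriptions the limiting solution is the free motion $u=u_\infty\pm\nu z$, taken modulo sign and the lattice. It exists for all $z\in\mathbb C$. Continuous dependence on initial data and parameters therefore gives locally uniform convergence.

Every subsequence has a further subsequence of this kind. Undoing the modular transformations proves the theorem, with $u_n=\pm u(\tau_n)$. ∎

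## References

[B] Yu. V. Brezhnev, *A tau-function solution to the sixth Painlevé transcendent*, arXiv:1011.1641.

[CKL1] Z. Chen, T.-J. Kuo, C.-S. Lin, *Hamiltonian system for the elliptic form of Painlevé VI equation*, arXiv:1506.06545.

[CKL2] Z. Chen, T.-J. Kuo, C.-S. Lin, *Unitary monodromy implies the smoothness along the real axis for some Painlevé VI equation, I*, arXiv:1610.01299.

[CL] S. Cantat, F. Loray, *Holomorphic dynamics, Painlevé VI equation and character varieties*, arXiv:0711.1579.

[DM] B. Dubrovin, M. Mazzocco, *Monodromy of certain Painlevé-VI transcendents and reflection groups*, Invent. Math. 141 (2000), 55–147.

[EG] A. Eremenko, A. Gabrielov, *Circular pentagons and real solutions of Painlevé VI equations*, arXiv:1611.01356.

[EGH] A. Eremenko, A. Gabrielov, A. Hinkkanen, *Exceptional solutions to the Painlevé VI equation*, arXiv:1602.04694.

[G1] D. Guzzetti, *On the critical behavior, the connection problem and the elliptic representation of a Painlevé VI equation*, Math. Phys. Anal. Geom. 4 (2001), 293–377; arXiv:1010.1330.

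[G2] D. Guzzetti, *Pole distribution of PVI transcendents close to a critical point*, arXiv:1104.5066.

[G3] D. Guzzetti, *A review of the sixth Painlevé equation*, Constr. Approx. 41 (2015), 495–527; arXiv:1210.0311.

[H] W. K. Hayman, *Meromorphic Functions*, Oxford, 1964.

[HJR] V. Heu, N. Joshi, M. Radnović, *Global asymptotics of the sixth Painlevé equation in Okamoto's space*, arXiv:2203.16016.

[J] M. Jimbo, *Monodromy problem and the boundary condition for some Painlevé equations*, Publ. RIMS 18 (1982), 1137–1161.

[Ma] Yu. I. Manin, *Sixth Painlevé equation, universal elliptic curve, and mirror of $\mathbb P^2$*, AMS Transl. (2) 186 (1998), 131–151.

[MR] G. McShane, I. Rivin, *Simple curves on hyperbolic tori*, arXiv:math/0005220.

[Sa] Y. Sasaki, *Value distribution of the sixth Painlevé transcendents in sectorial domains*, conference abstract, mathsoc.jp/~dfe/komaba07/sasaki.pdf.

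[Sh] S. Shimomura, *The sixth Painlevé transcendents and the associated Schlesinger equation*, Publ. RIMS 51 (2015), 417–463.

[St] N. Steinmetz, *Global properties of the Painlevé transcendents: new results and open questions*, Ann. Acad. Sci. Fenn. Math. 30 (2005), 71–98.
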